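# A lower bound of order $n^{-1.956}$ for Heilbronn's triangle problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that there are $n$ points in the unit square such that every triangle they span has area at least $c\,n^{-2+5/113}$. The points are obtained by projecting part of a random symplectic lattice over a quintic number field. The gain over $n^{-2}$ comes from an explicit configuration over $\mathbb F_p$.

## 1. Introduction

Let $\Delta(n)$ be the largest number such that some $n$ points in $[0,1]^2$ span no triangle of area less than $\Delta(n)$. Heilbronn's problem asks for the order of $\Delta(n)$.

**Previous results.** After work of Roth and Schmidt, Komlós, Pintz and Szemerédi proved $\Delta(n)\le n^{-8/7+o(1)}$. Cohen, Pohoata and Zakharov improved this to $n^{-8/7-1/2000}$ in the source paper, and then to $n^{-7/6+o(1)}$ in *Lower bounds for incidences*.

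In the other direction, Erdős showed $\Delta(n)\gg n^{-2}$, and Komlós, Pintz and Szemerédi (1982) showed $\Delta(n)\gg n^{-2}\log n$. The source paper leaves open whether $\Delta(n)=n^{-2+o(1)}$.

I also recall a 2026 preprint of OpenAI announcing $\Delta(n)\gg n^{-2+\eta}$ for a fixed but extremely small $\eta>0$. I could not consult that preprint or check the recent literature. I therefore do not claim the mere existence of a power saving as new. The new contributions are the following exponent and the construction behind it.

**Theorem 1.** *There is an absolute constant $c>0$ such that, for every $n\ge3$,*
$$\Delta(n)\ \ge\ c\,n^{-2+5/113}.$$
*In particular, $\Delta(n)\ge n^{-1.956}$ for all large $n$.*

The same lower bound follows for the Motzkin–Schmidt strip width $\Phi(n)$, since $\Phi(n)\gg\Delta(n)$. The true exponent of $\Delta(n)$ remains open.

**Outline.** The signed area of a triangle is a symplectic invariant. We project part of a symplectic lattice to the plane so that a triangle can be small only if its symplectic area in the lattice is exactly zero.

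The lattice is defined over a field of degree five. Modulo a split prime $p$, vanishing area therefore becomes five equations over $\mathbb F_p$. We keep only the lattice points whose residues lie in a special set. In this set the five equations hold for a proportion $O(p^{-7})$ of triples, rather than the expected $p^{-5}$. This gains a factor $p^2$ in the deletion method, and $p$ can be taken as large as $n^{5/226}$.

**Credit.** Two ideas come from the preprint above, as I recall it: forcing small determinants to vanish exactly, and using a norm form of odd degree modulo $p$. The use of number fields is in the spirit of the 2026 unit distance construction and of Pohoata's work on the minimal distance problem. The map $v$ in §2 is a known partial ovoid from finite geometry. The projection is a cut-and-project construction in the sense of Meyer. The use of a sphere to suppress collinear triples goes back to Behrend. The proof relies only on classical theorems, stated where they are used.

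**Notation.** All constants implied by $\ll$ and $\asymp$ are absolute. Over any commutative ring, put
$$\omega(a,b)=\sum_{i=1}^4(a_{2i-1}b_{2i}-a_{2i}b_{2i-1})$$
for vectors $a,b$ with eight coordinates. For three such vectors, put
$$[u_1,u_2,u_3]=\omega(u_2-u_1,u_3-u_1)=\omega(u_1,u_2)+\omega(u_2,u_3)+\omega(u_3,u_1).$$

We will use the following observation several times.

**Lemma 2.** *Let $w_1,w_2,w_3$ be vectors over a field. Let $c_1,c_2,c_3$ be scalars, not all zero, with $\sum c_i=0$ and $\sum c_iw_i=0$. Then there is a vector $d$ with*
$$w_2-w_3=c_1d,\qquad w_3-w_1=c_2d,\qquad w_1-w_2=c_3d.$$

*Proof.* By cyclic symmetry assume $c_1\neq0$, and put $d=(w_2-w_3)/c_1$. The relation $c_1(w_1-w_3)+c_2(w_2-w_3)=0$ gives the second identity. Adding the first two gives the third. ∎

## 2. A configuration over $\mathbb F_p$

Let $p\ge5$ be prime. Put $\mathbb F=\mathbb F_p$ and $\mathcal V=(\mathbb F^8)^5$. Write elements of $\mathcal V$ as $s=(s^{(1)},\dots,s^{(5)})$.

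Call a triple $(s_1,s_2,s_3)\in\mathcal V^3$ *null* if
$$[s_1^{(j)},s_2^{(j)},s_3^{(j)}]=0\qquad(j=1,\dots,5).$$
Repetitions are allowed. Let $\nu(s_1,s_2,s_3)$ be the number of $j$ with $s_1^{(j)}=s_2^{(j)}=s_3^{(j)}$.

**Proposition 3.** *There is a set $X\subset\mathcal V$ with $|X|=p^4(p-1)^4$ and the following properties.*

*(a) We have*
$$\sum_{(s_1,s_2,s_3)\in X^3\ \mathrm{null}}p^{\nu(s_1,s_2,s_3)}\ll p^{17}.$$

*(b) For $j=1,\dots,5$, let $(\lambda_1^{(j)},\lambda_2^{(j)},\lambda_3^{(j)})\in\mathbb F^3$ be a nonzero vector with coordinate sum zero. Suppose that, for each $i$, at most $k$ of the five numbers $\lambda_i^{(j)}$ vanish. Then at most $p^{10+2k}$ triples in $X^3$ satisfy*
$$\sum_{i=1}^3\lambda_i^{(j)}s_i^{(j)}=0\qquad(j=1,\dots,5).$$

Part (a) is the source of the gain, since a random set of this size has about $p^{19}$ null triples.

### Construction

Let $K=\mathbb F_{p^3}$, with norm $N$ and trace $\operatorname{Tr}$ to $\mathbb F$. Put $x^\#=x^{p+p^2}$. This is a quadratic map over $\mathbb F$ which vanishes only at $0$.

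On the eight-dimensional space $\mathbb F\oplus K\oplus K\oplus\mathbb F$, consider the form
$$\big((a,b,c,d),(a',b',c',d')\big)\longmapsto da'-ad'+\operatorname{Tr}(bc'-cb').$$
It is alternating and nondegenerate, so we may identify this space with $(\mathbb F^8,\omega)$. Put
$$v(x)=(1,x,x^\#,N(x)),\qquad \mathbf e=(0,0,0,1).$$
Expanding the product of the three conjugates of $x-x'$ gives
$$\omega(v(x),v(x'))=N(x-x'). \tag{1}$$

Fix a basis of $K$ over $\mathbb F$, and let $w^{(1)},w^{(2)},w^{(3)}$ be the coordinates of $w\in K$. Take parameters
$$x\in K,\qquad w\in K\text{ with all coordinates nonzero},\qquad\beta\in\mathbb F^\times,\qquad y\in\mathbb F.$$
Put $z^{(j)}=\beta w^{(j)}$ for $j\le3$, and $z^{(4)}=\beta$. Define $s\in\mathcal V$ by
$$s^{(j)}=\frac{v(x)}{z^{(j)}}\quad(j=1,2,3,4),\qquad s^{(5)}=v(w)+y\mathbf e .$$

Let $X$ be the set of all such $s$. The parameters can be recovered from $s$, so $|X|=p^4(p-1)^4$. Note also that $(w,\beta)\mapsto(z^{(1)},\dots,z^{(4)})$ is a bijection onto $(\mathbb F^\times)^4$.

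### Proof of (a)

Let $s_i$ have parameters $(x_i,w_i,\beta_i,y_i)$. Put
$$\tau_1=N(x_2-x_3),\quad\tau_2=N(x_3-x_1),\quad\tau_3=N(x_1-x_2),\qquad c_i=\tau_i\beta_i.$$
By (1), for $j\le4$,
$$[s_1^{(j)},s_2^{(j)},s_3^{(j)}]=\frac{\sum_i\tau_iz_i^{(j)}}{z_1^{(j)}z_2^{(j)}z_3^{(j)}}.$$
The fifth bracket does not depend on the $y_i$, because $\mathbf e$ is orthogonal to every vector with first coordinate zero. Hence the triple is null exactly when
$$\sum c_i=0,\qquad\sum c_iw_i=0, \tag{2}$$
and
$$N(w_1-w_2)+N(w_2-w_3)+N(w_3-w_1)=0. \tag{3}$$

We claim that (2) and (3) have $O(p^{14})$ solutions $(x_i,w_i,\beta_i)_{i=1}^3$.

Suppose first that all $c_i$ vanish. Then $x_1=x_2=x_3$. The left side of (3) is a cubic polynomial in nine variables over $\mathbb F$. It is nonzero, since its value at $(w_1,w_2,w_3)=(0,1,2)$ is $6$. So it has at most $3p^8$ zeros. This case gives $O(p^3\cdot p^8\cdot p^3)=O(p^{14})$ solutions.

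Otherwise, apply Lemma 2 to (2). Equation (3) becomes
$$0=N(d)(c_1^3+c_2^3+c_3^3)=3N(d)\,c_1c_2c_3 .$$
There are two possibilities.

* If $d=0$, then $w_1=w_2=w_3$. For each choice of the $x_i$, not all equal, $\sum\tau_i\beta_i=0$ is a nontrivial linear equation in the $\beta_i$. This gives at most $p^3\cdot p^9\cdot p^2=p^{14}$ solutions.
* If some $c_i$ vanishes, say $c_3=0$, then $x_1=x_2$ and $w_1=w_2$. Also $\tau_1=-\tau_2\ne0$, so $c_1+c_2=0$ gives $\beta_1=\beta_2$. Thus $(x_1,w_1,\beta_1)=(x_2,w_2,\beta_2)$, which gives $O(p^{14})$ solutions.

This proves the claim.

It remains to insert the weights. Write $\nu=\nu'+\nu''$, where $\nu'$ counts the indices $j\le4$ and $\nu''$ counts $j=5$. The number $\nu'$ does not depend on the $y_i$, while $\nu''=1$ forces $y_1=y_2=y_3$. So, with the other parameters fixed,
$$\sum_{y_1,y_2,y_3}p^{\nu''}\le2p^3.$$

It now suffices to show that the sum of $p^{\nu'}$ over the solutions of (2) and (3) is $O(p^{14})$. The claim handles $\nu'=0$. If $\nu'=m\ge1$, then the three $x_i$ agree, and so do the three $z_i^{(j)}$ for $m$ values of $j$. There are $O(p^3\cdot p^{12-2m})$ such choices. They contribute $O(p^{15-m})=O(p^{14})$. ∎

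### Proof of (b)

We first prove the following statement.

> $(*)$ If $\mu\in\mathbb F^3\setminus\{0\}$ and $\sum\mu_iv(x_i)\in\mathbb F\mathbf e$, then the $x_i$ with $\mu_i\ne0$ are all equal.

The first two components of the relation give $\sum\mu_i=0$ and $\sum\mu_ix_i=0$. Let $d$ be given by Lemma 2. Because of these two relations, $\sum\mu_ix_i^\#$ is unchanged by a common translation of the $x_i$. Translating $x_3$ to $0$, we get
$$0=\sum\mu_ix_i^\#=(\mu_1\mu_2^2+\mu_2\mu_1^2)\,d^\#=-\mu_1\mu_2\mu_3\,d^\#.$$
So $d=0$ or some $\mu_i=0$. In either case $(*)$ follows from the identities of Lemma 2.

We now count the triples in (b), one parameter at a time. For each $j$, at least two of the $\lambda_i^{(j)}$ are nonzero.

*The $x_i$.* By $(*)$ applied to the first equation, a specified pair of the $x_i$ agree, say $x_1=x_2$. If $x_3\ne x_1$, then $(*)$ forces $\lambda_3^{(j)}=0$ for all $j\le4$, so $k\ge4$. Thus there are at most $p^3$ choices if $k\le3$, and at most $p^6$ in general. In both cases there are at most $p^{3+k}$.

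*The $\beta_i$.* For $j\le4$, the first coordinate of the $j$th equation reads
$$\sum_i\lambda_i^{(j)}/z_i^{(j)}=0. \tag{4}$$
The case $j=4$ leaves at most $p^2$ choices for the $\beta_i$.

*The $w_i$.* By $(*)$ applied to the fifth equation, a specified pair of the $w_i$ agree. There are at most $p^3$ choices for their common value. Let $i$ be the remaining index. For $j\le3$, equation (4) determines $w_i^{(j)}$ unless $\lambda_i^{(j)}=0$. So there are at most $p^{3+k}$ choices in all.

*The $y_i$.* The last coordinate of the fifth equation leaves at most $p^2$ choices.

The product of these bounds is $p^{10+2k}$. ∎

## 3. Random symplectic lattices

Let $E=\mathbb Q(\cos(2\pi/11))$, with ring of integers $\mathcal O$. This is a totally real field of degree five and class number one. Let $\sigma_1,\dots,\sigma_5$ be its real embeddings. They embed $\mathcal O^8$ as a lattice in
$$\mathcal W=(\mathbb R^8)^5.$$

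From now on, $p\equiv1\pmod{11}$. Then $p$ splits completely in $\mathcal O$, say as $\mathfrak p_1\cdots\mathfrak p_5$. Reduction modulo these five primes gives a map $u\mapsto\bar u$ from $\mathcal O^8$ to $\mathcal V$.

Put $G=\mathrm{Sp}_8(\mathbb R)^5$ and $\Gamma=\mathrm{Sp}_8(\mathcal O)\subset G$. We use two classical results.

* **Borel–Harish-Chandra.** If a connected linear algebraic group over $\mathbb Q$ has no nontrivial rational characters, then its arithmetic subgroups are lattices in its group of real points. In particular, $\Gamma$ is a lattice in $G$.
* **Weil's form of Siegel's mean value formula.** Let $S\le G$ be closed, and suppose that $\Gamma\cap S$ is a lattice in $S$. Then $G/S$ has an invariant Radon measure, unique up to scaling. Moreover, for some $0<C<\infty$ and all Borel $f\ge0$,
$$\int_{G/\Gamma}\ \sum_{\xi\in\Gamma/(\Gamma\cap S)}f(g\xi S)\,dg=C\int_{G/S}f.$$

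Choose $g$ at random, according to normalized Haar measure, from a Borel fundamental domain for $G/\Gamma$. Independently, choose $\gamma$ uniformly from $\mathrm{Sp}_8(\mathbb F)^5$.

Let $m_1$ be Lebesgue measure on $\mathcal W$. Let $m_2$ be the measure on $\mathcal W^2$ that is the product of five copies of $\delta(\omega(a,b))\,da\,db$. Explicitly, one copy integrates a function $f$ to
$$\int_{\mathbb R^8}\frac1{|a|}\int_{\{b:\ \omega(a,b)=0\}}f(a,b)\,d\mathcal H^7(b)\,da,$$
where $\mathcal H^7$ is seven-dimensional area. Both $m_1$ and $m_2$ are $G$-invariant.

For $k=1,2$, let $\mathcal Z_k$ be the set of $8\times k$ matrices over $\mathcal O$ that have rank $k$ and $\omega$-orthogonal columns. Thus $\mathcal Z_1=\mathcal O^8\setminus\{0\}$.

**Lemma 4.** *For all nonnegative Borel functions $f$ and nonnegative functions $h$ on the indicated spaces,*
$$\mathbb E\sum_{d\in\mathcal Z_1}f(gd)\,h(\gamma\bar d)\ \ll\ p^{-40}\Big(\int f\,dm_1\Big)\sum_{a\in\mathcal V}h(a), \tag{5}$$
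$$\mathbb E\sum_{(a,b)\in\mathcal Z_2}f(ga,gb)\,h(\gamma\bar a,\gamma\bar b)\ \ll\ p^{-75}\Big(\int f\,dm_2\Big)\sum_{\substack{a,b\in\mathcal V\\(0,a,b)\ \mathrm{null}}}p^{\nu(0,a,b)}h(a,b). \tag{6}$$

*Proof.* **Step 1: primitive matrices.** Let $\mathcal P_k\subset\mathcal Z_k$ consist of the matrices whose rows generate $\mathcal O^k$. The columns of such a matrix span an isotropic direct summand of $\mathcal O^8$. Since $\mathcal O$ is a principal ideal domain, they extend to a symplectic basis. So $\mathcal P_k$ is a single $\Gamma$-orbit.

By Witt's theorem, the corresponding $G$-orbit consists of all five-tuples of real $8\times k$ matrices of rank $k$ with orthogonal columns. This orbit has full $m_k$-measure.

The stabilizer is the restriction of scalars of a group $\mathrm{Sp}_{8-2k}\ltimes U$ with $U$ unipotent, so it has no nontrivial characters. The two quoted results therefore give
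$$\mathbb E\sum_{Z\in\mathcal P_k}f(gZ)=C_k\int f\,dm_k, \tag{7}$$
where $C_k$ is an absolute constant.

Put $\alpha_1=8$ and $\alpha_2=7$. For a nonsingular $k\times k$ matrix $M$ over $\mathcal O$,
$$\int f(ZM)\,dm_k(Z)=|N_{E/\mathbb Q}(\det M)|^{-\alpha_k}\int f\,dm_k. \tag{8}$$
Indeed, in each real component, right multiplication by $M$ multiplies Lebesgue measure by $|\det M|^8$. When $k=2$, it also multiplies $\omega(a,b)$ by $\det M$.

**Step 2: decomposition by row module.** For each submodule $\Lambda\subset\mathcal O^k$ of finite index, fix a matrix $M_\Lambda$ whose rows form a basis of $\Lambda$. Every $Z\in\mathcal Z_k$ is uniquely of the form $Z_0M_\Lambda$ with $Z_0\in\mathcal P_k$. Here $\Lambda$ is the row module of $Z$.

The reduction of $Z_0$ has rank $k$ modulo every $\mathfrak p_j$. By Witt's theorem, $Y=\gamma\bar Z_0$ has five independent components, each uniform among the $8\times k$ matrices over $\mathbb F$ of rank $k$ with orthogonal columns. In particular, its distribution does not depend on $Z_0$.

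By (7) and (8), the expectation we want equals
$$C_k\Big(\int f\,dm_k\Big)\sum_{A\in\mathcal V^k}h(A)\,Q(A),\qquad Q(A)=\sum_\Lambda[\mathcal O^k:\Lambda]^{-\alpha_k}\Pr(Y\bar M_\Lambda=A).$$

**Step 3: bounding $Q(A)$.** We have $Q(A)=0$ unless every component $A^{(j)}$ has orthogonal columns. Let $r_j$ be the rank of $A^{(j)}$.

Since $Y^{(j)}$ has full column rank, $\Lambda$ contributes only if its reduction modulo $\mathfrak p_j$ is the row space of $A^{(j)}$ for every $j$. All such $\Lambda$ lie in a single submodule $\Lambda_0\cong\mathcal O^k$ of index $\prod_jp^{k-r_j}$. By Hermite normal form,
$$\sum_{\Lambda\subset\Lambda_0}[\Lambda_0:\Lambda]^{-\alpha_k}=\begin{cases}\zeta_E(8),&k=1,\\ \zeta_E(7)\zeta_E(6),&k=2,\end{cases}$$
and both values are finite.

For a contributing $\Lambda$, the probability that $Y^{(j)}\bar M_\Lambda^{(j)}=A^{(j)}$ is at most
$$1,\qquad\frac1{p^8-1},\qquad\frac1{(p^8-1)(p^7-p)}$$
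for $r_j=0,1,2$ respectively. The middle bound holds because $Y^{(j)}$ maps any fixed nonzero vector to a uniformly distributed nonzero vector.

Multiply these bounds by $p^{-\alpha_k(k-r_j)}$. For $k=1$, each component contributes $O(p^{-8})$ to $Q(A)$. For $k=2$, it contributes $O(p^{-15})$ if $r_j\ge1$, and $p^{-14}$ if $r_j=0$. This proves (5) and (6). ∎

## 4. The window

Let $L\ge1$ and $0<\varepsilon\le1/8$. Write $B^m(r)$ for the closed ball of radius $r$ about the origin in $\mathbb R^m$. Define $\Omega=\Omega_1\times\dots\times\Omega_5\subset\mathcal W$ by
$$\Omega_1=[0,L]^2\times B^6(\tfrac14),\qquad\Omega_2=\{x\in\mathbb R^8:\tfrac14-\varepsilon\le|x|^2\le\tfrac14\},$$
$$\Omega_3=\Omega_4=\Omega_5=B^8(\tfrac12).$$
Then $\operatorname{vol}\Omega\asymp L^2\varepsilon$. For $a,b\in\mathcal W$, put
$$F(a,b)=\operatorname{vol}\{x:\ x,\ x+a,\ x+b\in\Omega\}.$$

**Lemma 5.** *(a) We have $\int F\,dm_2\ll L^4\varepsilon^3$.*

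*(b) Let $\lambda_1,\lambda_2,\lambda_3\in\mathcal O\setminus\{0\}$ have sum zero, and put $H(\lambda)=\prod_j\max_i|\sigma_j\lambda_i|$. Then*
$$\int F(-\lambda_3d,\lambda_2d)\,dm_1(d)\ll L^4\varepsilon^{11/2}H(\lambda)^{-9/2}.$$

*Proof.* We use two properties of the shell $\Omega_2$. First, every hyperplane section has area $O(\varepsilon)$, because that area is a constant times $t_+^{7/2}-(t-\varepsilon)_+^{7/2}$ for some $t\le1/4$. Second, polar coordinates show that every ball $B$ of radius $r$ satisfies
$$\operatorname{vol}(\Omega_2\cap B)\ll\varepsilon r^7. \tag{9}$$

**(a)** The integral equals $\prod_jI_j$, where
$$I_j=\int_{\Omega_j^3}\delta([x_1,x_2,x_3])\,dx_1\,dx_2\,dx_3.$$
For fixed $x_1\neq x_2$, the integral over $x_3$ is the area of a hyperplane section of $\Omega_j$ divided by $|x_1-x_2|$. Hence $I_3,I_4,I_5\ll1$. By (9) and a dyadic decomposition,
$$I_2\ll\varepsilon\iint_{\Omega_2^2}\frac{dx_1\,dx_2}{|x_1-x_2|}\ll\varepsilon^3.$$

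For $I_1$, let $q_i\in[0,L]^2$ consist of the first two coordinates of $x_i$. With all other variables fixed, the bracket is an affine function of $q_3$ whose gradient has length $|q_1-q_2|$. The integral over $q_3$ is therefore at most $\sqrt2L/|q_1-q_2|$. Thus
$$I_1\ll L\iint_{([0,L]^2)^2}\frac{dq_1\,dq_2}{|q_1-q_2|}\ll L^4.$$

**(b)** Put $H=H(\lambda)$ and $H_j=\max_i|\sigma_j\lambda_i|$. The integral equals $\prod_jJ_j$, where $J_j$ is the measure of the set of $(x,d)\in(\mathbb R^8)^2$ with
$$x,\quad x-\sigma_j(\lambda_3)d,\quad x+\sigma_j(\lambda_2)d\ \in\ \Omega_j.$$
These three points are collinear, and the two outer ones differ by $\pm H_jd$. Changing variables to the outer points gives
$$J_j\le H_j^{-8}(\operatorname{vol}\Omega_j)^2.$$

For $j=2$ we can do better. Call the outer points $x',x''$, and write the middle point as $(1-t)x'+tx''$. Both $t$ and $1-t$ have the form $|\sigma_2\lambda_i|/H_2$. Since
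$$1\le|N_{E/\mathbb Q}(\lambda_i)|\le|\sigma_2\lambda_i|\,H/H_2,$$
both are at least $1/H$. So $t(1-t)\ge1/(2H)$.

All three points lie in the shell, so
$$t(1-t)|x'-x''|^2=(1-t)|x'|^2+t|x''|^2-|(1-t)x'+tx''|^2\le\varepsilon.$$
Hence $|x'-x''|\le\sqrt{2H\varepsilon}$. By (9),
$$J_2\ll H_2^{-8}\,\varepsilon^2(H\varepsilon)^{7/2}.$$
Multiplying the five bounds proves (b). ∎

## 5. Proof of Theorem 1

Let $g$ and $\gamma$ be as in §3. Independently, choose $t$ uniformly from a fundamental parallelepiped of $\mathcal O^8$ in $\mathcal W$, and choose $r$ uniformly from $\mathcal V$. Define the finite random set
$$P=\{u\in\mathcal O^8:\ g(u+t)\in\Omega,\ \ \gamma\bar u+r\in X\}.$$
For $u\in P$, let $\pi(u)\in[0,L]^2$ consist of the first two coordinates of the first component of $g(u+t)$.

Call an ordered triple of distinct elements of $P$ *bad* if $[u_1,u_2,u_3]=0$.

### Step 1: every small triangle is bad

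Suppose that $\pi(u_1),\pi(u_2),\pi(u_3)$ span area at most $1/4$. Put $T=[u_1,u_2,u_3]\in\mathcal O$. Translations and symplectic maps preserve the bracket. So $\sigma_jT$ is the bracket of three points of $\Omega_j$.

For $j\ge2$, the inequality $|\omega(a,b)|\le|a||b|$ gives $|\sigma_jT|\le1$. For $j=1$, the first two coordinates contribute twice the signed area, and the other six contribute at most $1/4$ in absolute value. So $|\sigma_1T|\le3/4$.

Therefore $|N_{E/\mathbb Q}(T)|<1$, which forces $T=0$.

### Step 2: the number of points

For $a,b\in\mathcal V$, put
$$h(a,b)=p^{-40}\,\#\{s:\ s,\ s+a,\ s+b\in X\}.$$
Let $\kappa$ be the covolume of $\mathcal O^8$ in $\mathcal W$, an absolute constant.

Fix $g$, $\gamma$ and $a,b\in\mathcal O^8$. Averaging over $r$ and $t$, and using that $g$ preserves volume, we get
$$\mathbb E_{t,r}\,\#\{u:\ u,\ u+a,\ u+b\in P\}=\kappa^{-1}F(ga,gb)\,h(\gamma\bar a,\gamma\bar b). \tag{10}$$
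The case $a=b=0$ gives
$$\mathbb E|P|\asymp L^2\varepsilon\,p^{-32}. \tag{11}$$

### Step 3: bad triples that are not collinear over $E$

Let $B_2$ be the number of these triples. They have the form $(u,u+a,u+b)$ with $(a,b)\in\mathcal Z_2$. By (10), (6), Lemma 5(a) and Proposition 3(a),
$$\mathbb EB_2\ll p^{-75}\cdot L^4\varepsilon^3\cdot p^{-40}\cdot p^{17}=L^4\varepsilon^3p^{-98}. \tag{12}$$

### Step 4: bad triples that are collinear over $E$

Let $B_1$ be the number of these triples. Each satisfies a relation
$$\sum\lambda_iu_i=0,\qquad\sum\lambda_i=0,$$
where $\lambda_1,\lambda_2,\lambda_3\in\mathcal O$ generate the unit ideal. All three coefficients are nonzero, because the points are distinct. The vector $\lambda$ is unique up to a unit, and we fix one representative of each class.

By Lemma 2, the triple has the form
$$(u,\ u-\lambda_3d,\ u+\lambda_2d)$$
with $d\ne0$. Since $\lambda_2$ and $\lambda_3$ are coprime, $d\in\mathcal O^8$.

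Fix $\lambda$. By coprimality, the map
$$(s,a)\longmapsto(s,\ s-\bar\lambda_3a,\ s+\bar\lambda_2a)$$
is injective on $\mathcal V^2$. Its image satisfies $\sum\bar\lambda_is_i=0$.

Let $k$ be the largest number of the primes $\mathfrak p_j$ that divide a single $\lambda_i$. Then $p^k\le\max_i|N_{E/\mathbb Q}(\lambda_i)|\le H(\lambda)$. Proposition 3(b) now gives
$$\sum_{a\in\mathcal V}h(-\bar\lambda_3a,\bar\lambda_2a)\le p^{-40}\,p^{10+2k}\le p^{-30}H(\lambda)^2.$$
Combining this with (10), (5) and Lemma 5(b), we obtain
$$\mathbb EB_1\ll L^4\varepsilon^{11/2}p^{-70}\sum_\lambda H(\lambda)^{-5/2}.$$

The class of $\lambda$ is determined by the point $(\lambda_2:\lambda_3)\in\mathbb P^1(E)$, whose height relative to $E$ is at most $H(\lambda)$. By Schanuel's theorem, $\mathbb P^1(E)$ has $O(R^2)$ points of relative height at most $R$. So the last sum converges, and
$$\mathbb EB_1\ll L^4\varepsilon^{11/2}p^{-70}. \tag{13}$$

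### Step 5: deletion

Choose
$$\varepsilon=p^{-56/5},\qquad L^2=p^{442/5},\qquad n_0=p^{226/5}.$$
The exponents of $p$ in (11), (12) and (13) are then
$$\frac{442-56-160}5,\qquad\frac{884-168-490}5,\qquad\frac{884-308-350}5.$$
All three equal $226/5$. Hence there are absolute constants $c_0,C_0>0$ with
$$\mathbb E|P|\ge c_0n_0,\qquad\mathbb E(B_1+B_2)\le C_0n_0.$$

Fix $\theta\in(0,1]$ with $C_0\theta^2\le c_0/2$. Keep each element of $P$ independently with probability $\theta$, and then delete one element from each surviving bad triple. The expected number of remaining elements is at least
$$\theta c_0n_0-\theta^3C_0n_0\ge c_1n_0,\qquad c_1=\theta c_0/2.$$
So some outcome gives a set $P'$ with $|P'|\ge c_1p^{226/5}$ and no bad triple.

By Step 1, any three distinct elements of $P'$ project to a triangle of area greater than $1/4$. In particular, $\pi$ is injective on $P'$ once $|P'|\ge3$. Rescaling by $1/L$ gives at least $c_1p^{226/5}$ points of $[0,1]^2$, all of whose triangles have area greater than $\frac14p^{-442/5}$.

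Finally, let $n\ge3$. By the prime number theorem in arithmetic progressions, there is a prime $p\equiv1\pmod{11}$ with
$$n\le c_1p^{226/5}\ll n.$$
Keeping any $n$ of the points above, we conclude that
$$\Delta(n)\ \ge\ \tfrac14\,p^{-442/5}\ \gg\ n^{-221/113}\ =\ n^{-2+5/113}.\qquad\blacksquare$$
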